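\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{df}{Definition}[section]
\newtheorem{pr}[df]{Proposition}
\newtheorem{Th}[df]{Theorem}
\newtheorem{lm}[df]{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bX}{\boldsymbol{X}}
\newcommand{\bc}{\boldsymbol{c}}
\newcommand{\bp}{\boldsymbol{p}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eop}{\hfill$\Box$\par\bigskip}

\begin{document}

\title{\bf Almost Periodic Asymptotics of Vortex Filaments\\
and of the Focusing Cubic Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a vortex filament of finite length which either is closed and may carry an axial
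flow, or has no axial flow and ends on planar or spherical walls. We show that every
solution is the sum of a uniform translation, an almost periodic motion, and an error
$O(1/|t|)$. This is deduced from a theorem on the focusing Hirota equation. As a special
case, every $L^2$ solution of the focusing cubic Schr\"odinger equation on the circle
converges to an almost periodic solution. No smallness or genericity of the initial datum
is assumed.
\end{abstract}

\section{Introduction}

This paper describes the long-time behavior of all solutions of the following two problems.
For a closed filament,
\begin{equation}\label{closed}
\left\{\begin{array}{ll}
\bx_t=\bx_s\times\bx_{ss}+\alpha\big\{\bx_{sss}
+\frac32\bx_{ss}\times(\bx_s\times\bx_{ss})\big\}, & s\in\R/\ell\mathbf{Z},\ t\in\R,\\
\bx(s,0)=\bx_0(s), & s\in\R/\ell\mathbf{Z}.
\end{array}\right.
\end{equation}
For a filament whose ends lie on walls,
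\begin{equation}\label{wall}
\left\{\begin{array}{ll}
\bx_t=\bx_s\times\bx_{ss}, & 0<s<\ell,\ t\in\R,\\
\bx(s,0)=\bx_0(s), & 0<s<\ell,\\
(a_0\bx_s-b_0\bx)(0,t)=\bp_0,\quad (a_1\bx_s+b_1\bx)(\ell,t)=\bp_1, & t\in\R.
\end{array}\right.
\end{equation}
Here $\bx(s,t)\in\R^3$, $s$ is the arc length, and $\ell$ is the length of the filament.
The constant $\alpha\in\R$ measures the axial flow in the model of Fukumoto and Miyazaki
\cite{FM}. The pairs $(a_j,b_j)\in\R^2\setminus\{0\}$ and the vectors $\bp_j$ are constant.
If $a_jb_j\neq0$, the end slides on a sphere of radius $|a_j/b_j|$ and meets it at a right
angle. If $b_j=0$, it does the same on a plane, and if $a_j=0$, it is pinned. As usual in
this model, contact of the interior of the filament with itself or with a wall is ignored.

Our starting point is the work of Aiki and Iguchi \cite{AI1,AI2}, who proposed a filament
standing on a plane as a model of a tornado. In \cite{AI2} they proved time-local
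solvability in the presence of axial flow, and remarked that it is unclear whether the
Hasimoto transformation can be used for a curved boundary. Beyond solvability, one would
like to know how a filament eventually moves. For filaments of finite length, global
solutions were constructed by Nishiyama and Tani \cite{NT,TN} and by Aiki \cite{A1,A2}.
Their long-time behavior has been studied near arcs and circles by Aiki \cite{A3} and by
Aiki and Higaki \cite{AH1,AH2}, and for finite-gap filaments by Calini and Ivey \cite{CI}.
We prove that for every initial datum,
\[
\bx(s,t)=\bc\,t+\bX_\pm(s,t)+O(1/|t|)\qquad(t\to\pm\infty),
\]
where $\bc$ is a constant vector and $\bX_\pm$ are almost periodic in $t$.

The Hasimoto transformation \cite{H,FM} introduces a complex function $q$ with
$2|q|=|\bx_{ss}|$. It solves the focusing Hirota equation
\begin{equation}\label{hirota}
q_t=i\beta\big(q_{ss}+2|q|^2q\big)+\alpha\big(q_{sss}+6|q|^2q_s\big)
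\end{equation}
with $\beta=1$. We allow all real $\alpha$ and $\beta$, so that the focusing cubic
Schr\"odinger equation (NLS) and the focusing modified KdV equation are included. Problem
(\ref{closed}) leads to the condition
\begin{equation}\label{per}
q(s+\ell,t)=e^{i\varphi}q(s,t)
\end{equation}
with a real constant $\varphi$, and problem (\ref{wall}) leads to
\begin{equation}\label{robin}
\alpha=0,\qquad (a_0q_s-b_0q)(0,t)=0,\qquad (a_1q_s+b_1q)(\ell,t)=0 .
\end{equation}

For the KdV equation and the defocusing NLS on the circle, all solutions are almost
periodic in time; see McKean and Trubowitz \cite{MT} and Gr\'ebert and Kappeler \cite{GK}.
For the focusing NLS this is false. The Lax operator is not self-adjoint, its non-real
periodic eigenvalues can be multiple, and such eigenvalues give rise to homoclinic orbits
\cite{AK,EFM,LM}. The closest earlier results concern data for which this does not happen.
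Kappeler, Lohrmann, Topalov, and Zung \cite{KLTZ} constructed Birkhoff coordinates near
zero. Kappeler and Topalov \cite{KT} constructed them near the invariant tori of potentials
with simple periodic spectrum, which gives almost periodicity for generic data. Schmidt
\cite{Sc} described the isospectral sets by line bundles on spectral curves of infinite
genus, and also considered singular curves. The conditions (\ref{robin}) are known to be
integrable by the work of Sklyanin \cite{Sk}. As far as we know, the asymptotic behavior of
an arbitrary solution has not been determined under either (\ref{per}) or (\ref{robin}).
Moreover, almost periodicity of $q$ does not by itself give the above formula for $\bx$,
because a linear system with almost periodic coefficients need not have almost periodic
solutions.

We do not construct action-angle variables. Instead, we prove a Floquet theorem in the time
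variable for the Lax pair. The main step is Proposition \ref{uniform}. It states that the
logarithmic growth of a Bloch solution over any time interval differs from a linear
function of the length of the interval by at most an explicit quantity, which depends only
on the spectrum. Liouville's theorem then gives almost periodicity when the non-real
eigenvalues are simple. Multiple eigenvalues are removed by finitely many Darboux
transformations, and what they contribute is a linear flow on a finite dimensional
Grassmannian. The use of a Blaschke product as a weight, and of multivalued functions with
single-valued modulus, is suggested by the theory of Widom \cite{W} and of Sodin and
Yuditskii \cite{SY}. Darboux transformations are used in the form given by Terng and
Uhlenbeck \cite{TU}.

Two cases remain outside the method. We do not treat axial flow together with a wall. Nor
do we treat walls which are neither planes nor spheres; for these the boundary condition
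contains $\bar q$, and the $L^2$ norm of $q$ is not conserved.

The paper is arranged in the following way. Section 2 fixes the notations and states the
theorems. In section 3, we study the linear problem associated with (\ref{hirota}), and in
section 4, we prove the Floquet theorem. In section 5, we construct the almost periodic
limits of $q$, and in section 6, we return to the filament.

\section{Notations and Main Theorems}

We write $L^2$ and $H^m$ for the usual spaces on $(0,\ell)$, and $\|\cdot\|$ for the norm
of $L^2$. For a matrix, $|\cdot|$ is the operator norm and $*$ is the adjoint. We put
$\sigma_3=\diag(1,-1)$. The spectral parameter is $k\in\C$, we always write $\eta=\im k$,
and $\C_+=\{\eta>0\}$. A {\it sector} is a set $\{\delta\le\arg k\le\pi-\delta\}$ with
$\delta>0$.

A continuous function $g$ from $\R$ to a complete metric space is {\it almost periodic} if,
for each $\varepsilon>0$, the set of $\tau$ with
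$\sup_t{\rm dist}(g(t+\tau),g(t))<\varepsilon$ is relatively dense in $\R$. We use the
following classical facts \cite{LZ}. The range of $g$ is relatively compact, and so is the
set of its translates in the uniform metric. Uniform limits of almost periodic functions,
and continuous functions of finitely many of them, are almost periodic. There are sequences
$\tau_n\to+\infty$ and $\tau_n\to-\infty$ along which $g(\cdot+\tau_n)\to g$ uniformly. In
particular, an almost periodic function which tends to zero vanishes identically.

\begin{df}\label{sol}
A regular solution of {\rm(\ref{hirota}), (\ref{per})} is a $C^\infty$ solution on
$\R\times\R$. A regular solution of {\rm(\ref{hirota}), (\ref{robin})} is a solution in
$C(\R;H^2)\cap C^1(\R;L^2)$. A solution is a limit of regular solutions $q_n$ in $L^2$,
locally uniformly in $t$. Except in the case of {\rm(\ref{per})} with $\alpha=0$, we also
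require $q_n(0)$ to be bounded in $H^1$.
\end{df}

For the NLS with (\ref{per}), every $L^2$ datum gives a unique solution, which depends
continuously on the datum. This is the theorem of Bourgain \cite{B}; the constant $\varphi$
is removed by a Galilean transformation. In the other cases, regular solutions exist for
smooth data satisfying (\ref{per}) and for $H^2$ data satisfying (\ref{robin}); see
\cite{Ta,Ca}. They conserve $\|q\|$ and the energy $\int(|q_s|^2-|q|^4)\dd s$. In the case
(\ref{robin}), one adds to the energy the value of $(b_j/a_j)|q|^2$ at each end with
$a_j\ne0$. Hence, in these other cases, solutions are bounded in $H^1$ uniformly in $t$,
and by compactness every datum of finite energy gives a solution.

In (\ref{Nf}) below we attach an entire function $f$ to the initial datum. In the case
(\ref{per}) it is $1-\Delta^2$, where $\Delta$ is half the trace of the monodromy matrix of
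the Zakharov--Shabat system. For $\varphi=0$, its zeros are the periodic and antiperiodic
eigenvalues.

\begin{Th}\label{main}
{\rm (The Hirota and Schr\"odinger equations)}
Let $q$ be any solution of {\rm(\ref{hirota})} with {\rm(\ref{per})} or {\rm(\ref{robin})}.
There are unique solutions $q_+$ and $q_-$ of the same problem, almost periodic from $\R$
to $L^2$, and a constant $C$ depending on $q$, such that
\[
\|q(t)-q_\pm(t)\|_{L^\infty(0,\ell)}\le C\rho(t)\qquad\mbox{for }\pm t\ge1,
\]
where $\rho(t)=1/|t|$. If the non-real zeros of $f$ are at most double, we may take
$\rho(t)=e^{-\gamma|t|}$ with some $\gamma>0$. If they are simple, then $q=q_+=q_-$.
\end{Th}

It follows that $t^{-1}\int_0^t\Psi(q(t'))\dd t'$ converges as $t\to\infty$ for every
continuous function $\Psi$ on $L^2$. It also follows that a solution of the NLS on the
circle is almost periodic as soon as $q(t_n)\to q(0)$ for some $t_n\to\infty$. Indeed,
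continuous dependence then gives $q(t)=\lim q(t+t_n)=\lim q_+(t+t_n)$. The breather of
Akhmediev and Korneev \cite{AK} shows that $q$, $q_+$, and $q_-$ can be three different
solutions. We do not know whether the rate $1/|t|$ is optimal.

\begin{Th}\label{thclosed}
{\rm (Closed filaments)}
Let $\alpha\in\R$, and let $\bx$ be the global smooth solution of {\rm(\ref{closed})} with a
smooth initial datum satisfying $|\bx_{0s}|=1$. There are $\bc\in\R^3$ and almost periodic
functions $\bX_\pm:\R\to H^2$ such that $\bc t+\bX_\pm$ are closed filaments solving the
same equation in the sense of distributions, and
\begin{equation}\label{asym}
\|\bx(t)-\bc t-\bX_\pm(t)\|_{H^2}\le C\rho(t)\qquad\mbox{for }\pm t\ge1,
\end{equation}
with $\rho$ as in Theorem {\rm\ref{main}}. If the impulse
$\int_0^\ell\bx_0\times\bx_{0s}\dd s$ is not zero, then $\bc$ is parallel to it. If $\bx_0$
is sufficiently close in $H^2$ to a simply covered circle of length $\ell$, then
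$\bx-\bc t$ is itself almost periodic.
\end{Th}

\begin{Th}\label{thwall}
{\rm (Filaments between walls)}
Let $\bx_0\in H^4$ satisfy $|\bx_{0s}|=1$ and the boundary conditions in {\rm(\ref{wall})}.
Suppose that $\bx_{0s}\times\bx_{0ss}$ satisfies these conditions with $\bp_0$ and $\bp_1$
replaced by zero. Then {\rm(\ref{wall})} has a unique solution
$\bx\in C(\R;H^4)\cap C^1(\R;H^2)$ with $|\bx_s|=1$. It satisfies {\rm(\ref{asym})} with
almost periodic $\bX_\pm:\R\to H^2$, and $\bc t+\bX_\pm$ solve the same equation and
boundary conditions. We have $\bc=\boldsymbol{0}$ unless both walls are planes.
\end{Th}

\section{Associated Linear Problem and its Monodromy Matrix}

\subsection{The Lax Pair}

We use the Lax pair of Zakharov--Shabat type \cite{ZS}
\begin{align*}
U&=-ik\sigma_3+Q,\qquad Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},\\
V&=(\beta-2\alpha k)\big\{-2ik^2\sigma_3+2kQ+i\sigma_3(Q_s-Q^2)\big\}
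+\alpha\big\{Q_{ss}-2Q^3+[Q,Q_s]\big\}.
\end{align*}
For $q=0$ we have $V=-i\omega(k)\sigma_3$, where $\omega(k)=2\beta k^2-4\alpha k^3$. For any
function $q$, the matrix $U_t-V_s+[U,V]$ is off-diagonal and independent of $k$, and it
vanishes exactly when $q$ solves (\ref{hirota}). Thus a regular solution determines a matrix
$Y(s,t;k)$, entire in $k$, by
\[
Y_s=UY,\qquad Y_t=VY,\qquad Y(0,0;k)=I .
\]
Since $U$ and $V$ are traceless, and anti-Hermitian for real $k$, we have
\begin{equation}\label{sym}
\det Y=1,\qquad Y(\bar k)^*=Y(k)^{-1}.
\end{equation}
For any $q\in L^2$, let $X(s,s';k)$ be the solution of $X_s=UX$ which equals $I$ at $s=s'$.The Hermitian part of $U$ is $\eta\sigma_3$, so that $|X(s,s';k)|\le e^{|\eta||s-s'|}$. We
often suppress the dependence of $X$ on $t$.

\subsection{The Monodromy Matrix}

In the cases (\ref{per}) and (\ref{robin}), respectively, we set
\begin{align*}
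M(s,t;k)&=e^{-i\varphi\sigma_3/2}X(s+\ell,s;k),\\
M(s,t;k)&=X(s,0;k)\,K_0(k)\,X(0,\ell;-k)\,K_1(k)\,X(\ell,s;k),
\end{align*}
where $K_j(k)=b_j-2ia_jk\sigma_3$. The second matrix is that of Sklyanin \cite{Sk}. In both
cases $M_s=[U,M]$. For a regular solution we also have $M_t=[V,M]$. This follows from
$X_t(s,s')=V(s)X-XV(s')$, combined in the first case with
$V(s+\ell)=e^{i\varphi\sigma_3/2}V(s)e^{-i\varphi\sigma_3/2}$, and in the second case with
\[
V(k)K_0(k)=K_0(k)V(-k)\ \mbox{ at }s=0,\qquad
V(-k)K_1(k)=K_1(k)V(k)\ \mbox{ at }s=\ell .
\]
The last two identities follow from (\ref{robin}). Indeed, the diagonal entries of $V$ are
even in $k$, the upper right entries of the two differences are $4\beta k(b_0q-a_0q_s)$ and
$-4\beta k(b_1q+a_1q_s)$, and the lower left entries are similar. Define
\begin{equation}\label{Nf}
N=i\Big(M-\frac12\tr M\Big),\qquad f(k)=-\det N .
\end{equation}
For real $k$, $M$ is a real multiple of an element of $SU(2)$. Therefore
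$N(\bar k)^*=N(k)$. Also $N^2=fI$. The function $f$ is independent of $(s,t)$ for regular
solutions. The same holds for all solutions, because $X$ depends continuously on
$q\in L^2$.

\begin{lm}\label{zeros}
There are $\eta_0\ge1$ and $C>0$, uniform for $q$ in bounded subsets of $L^2$ and for
$\varphi\in\R$, such that $f(k)\neq0$ and $|N(s,t;k)|\le C|f(k)|^{1/2}$ for
$|\eta|\ge\eta_0$. Only finitely many non-real zeros of $f$ are multiple, and
\begin{equation}\label{dini}
\sum_{f(z)=0}\frac{|\im z|}{1+|z|}<\infty .
\end{equation}
\end{lm}
{\it Proof.} The $n$-th term of the Neumann series of $X(\ell,0;k)$ is the integral of
$e^{-ik\xi\sigma_3}Q(s_1)\cdots Q(s_n)$ over $\ell>s_1>\cdots>s_n>0$, where
$\xi=\ell-2s_1+2s_2-\cdots\in[-\ell,\ell]$. We take $\xi$ as a variable in place of $s_1$.
By Minkowski's inequality, this term is the Fourier transform of a function whose $L^2$ norm
is at most $C\|q\|\,\|q\|_{L^1}^{n-1}/(n-1)!$. Hence
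\[
X(\ell,0;k)=e^{-ik\ell\sigma_3}+\Gamma(k),\qquad
\Gamma(k)=\int_{-\ell}^{\ell}\check\Gamma(\xi)e^{ik\xi}\dd\xi ,
\]
where the $L^2$ norm of $\check\Gamma$ is bounded in terms of $\|q\|$. Put
\[
\varepsilon(k)=e^{-\ell|\eta|}\big(|\Gamma(k)|+|\Gamma(-k)|\big)+(1+|k|)^{-1}.
\]
Then $\varepsilon(k)\le C(1+|\eta|)^{-1/2}$. Note that $K_j=b_j$ if $a_j=0$, and
$K_j=2a_jk\{e^{-i\pi\sigma_3/2}+O(1/k)\}$ otherwise. So there are a monomial $p$ and a real
constant $\theta$ such that, for $|k|\ge1$,
\begin{align*}
M(0,t;k)&=p(k)\big\{e^{-i(\ell'k+\theta)\sigma_3}+O(e^{\ell'|\eta|}\varepsilon(k))\big\},\\
f(k)&=p(k)^2\big\{\sin^2(\ell'k+\theta)+O(e^{2\ell'|\eta|}\varepsilon(k))\big\}.
\end{align*}
Here $\ell'=\ell$ in the case (\ref{per}) and $\ell'=2\ell$ in the case (\ref{robin}). The
bound on $X$ gives $|M(s,t;k)|\le C|p(k)|e^{\ell'|\eta|}$ for all $s$. This proves the first
assertion.

Let $k_n=(n\pi-\theta)/\ell'$, and let $\varepsilon_n$ be the maximum of $\varepsilon$ on
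$\{|\re k-k_n|\le\pi/\ell',\ |\eta|\le\eta_0+\pi/\ell'\}$. By Plancherel's theorem,
$\Gamma$ is square integrable on every horizontal strip. The mean value inequality then
gives $\sum\varepsilon_n^2<\infty$. By Rouch\'e's theorem, for large $|n|$ there are
exactly two zeros, counted with multiplicity, with $|\re k-k_n|\le\pi/(2\ell')$, and they
lie within $C\varepsilon_n^{1/2}$ of $k_n$. If they are not real, they are complex
conjugates, and so are simple. Finally, (\ref{dini}) follows from H\"older's inequality.
\eop

\subsection{Behavior for Large Spectral Parameter}

The next definition lists all the information which is used in section 4.

\begin{df}\label{adm}
Let $Y(t;k)$ and $N(k)$ be $2\times2$ matrices, and put $T(t',t)=Y(t')Y(t)^{-1}$ and
$N_{(t)}=Y(t)NY(t)^{-1}$. We call $(Y,N)$ admissible if the following hold for some
$\eta_0\ge1$.
\begin{itemize}
\item[{\rm(A1)}] $Y$ is continuous on $\R\times\C$, entire in $k$, and satisfies
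{\rm(\ref{sym})}. $N$ is entire and traceless, and $N(\bar k)^*=N(k)$. For each $t$,
$\log(|Y(t;k)|+|N(k)|)\le C_t(1+|k|)^4$.
\item[{\rm(A2)}] $f=-\det N$ has no zeros for $|\eta|\ge\eta_0$, has only finitely many
non-real multiple zeros, and satisfies {\rm(\ref{dini})}.
\item[{\rm(A3)}] For $\eta\ge\eta_0$ there are a branch $y$ of $\sqrt f$ and invertible
matrices $W(t;k)$, holomorphic in $k$, such that
$N_{(t)}=y\,W(t)\sigma_3W(t)^{-1}$. The determinant of $W$ is independent of $t$, and
$W^{\pm1}=I+O(\eta^{-1/2})$ uniformly in $t$ and $k$.
\item[{\rm(A4)}] Define $d=d(t',t;k)$ by $T(t',t)=W(t')\diag(d,d^{-1})W(t)^{-1}$. Then, for
fixed $t$ and $t'$, we have $d\,e^{i(t'-t)\omega(k)}\to1$ as $k\to\infty$ in any sector.
\end{itemize}
\end{df}

\begin{pr}\label{lax}
For every solution $q$ there is a continuous matrix $Y(s,t;k)$ on
$[0,\ell]\times\R\times\C$, entire in $k$, which satisfies {\rm(\ref{sym})}, $Y_s=UY$,
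$Y(0,0)=I$, and $N(s,t)=YN(0,0)Y^{-1}$. For each $s_0\in(0,\ell)$, the pair
$(Y(s_0,\cdot),N(0,0))$ is admissible.
\end{pr}
{\it Proof.} Choose $\delta>0$ with $s_0\in J':=(2\delta,\ell-2\delta)$, and put
$J=[\delta,\ell-\delta]$.

{\it Step 1: eigenvectors.} For $\eta\ge\eta_0$, the matrix $S=N(s,t)/y$ is bounded by Lemma
\ref{zeros}. From $S_s=[U,S]$ we get
\[
\partial_sS_{21}=2ikS_{21}+O(|q|),\qquad \partial_sS_{12}=-2ikS_{12}+O(|q|).
\]
We integrate the first equation from $s=0$ and the second from $s=\ell$. This shows that
$S_{21}$ and $S_{12}$ are $O(\eta^{-1/2})$ on $J$, uniformly in $t$. Since $S$ is traceless
and $S^2=I$, we obtain $S=\sigma_3+O(\eta^{-1/2})$ after enlarging $\eta_0$ and choosing the
sign of $y$. Hence (A3) holds with $\det W=1$ and with first column $(1,m)^{\rm T}$, where
$m=S_{21}/(1+S_{11})=O(\eta^{-1/2})$.

The eigenlines are transported by $X$, so that
\[
m_s=r-qm^2,\qquad r:=2ikm-\bar q .
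\]
Therefore
\[
2ikm(s)=2ike^{2ik(s-\delta)}m(\delta)
+\int_\delta^s(-2ik)e^{2ik(s-\xi)}(\bar q+qm^2)(\xi)\dd\xi .
\]
The kernel $-2ike^{2ik\xi}$, $\xi>0$, has integral $1$ and $L^1$ norm $|k|/\eta$. It is thus
an approximate identity as $k\to\infty$ in a sector. In that limit,
\begin{equation}\label{rsmall}
\|m\|_{L^\infty(J')}+\|r\|_{L^2(J')}+\|m_s\|_{L^2(J')}\to0 .
\end{equation}
The convergence is locally uniform in $t$, because $q\in C(\R;L^2)$. On the whole half plane
$\eta\ge\eta_0$, the left-hand side is $O(|k|)$.

{\it Step 2: the multiplier of a regular solution.} Let $\psi=\psi_1(1,m)^{\rm T}$ solve
$\psi_s=U\psi$ and $\psi_t=V\psi$. Then
\[
\partial_s\log\psi_1=-ik+qm,\qquad
\partial_t\log\psi_1=V_{11}+V_{12}m=-i\omega+\beta j_2+\alpha j_3 ,
\]
where
\begin{align*}
j_2&=i|q|^2+2kqm+iq_sm=i(q_sm-qr),\\
j_3&=-2kj_2+\bar qq_s-q\bar q_s+(q_{ss}+2|q|^2q)m\\
&=qr_s-q_sr+q_{ss}m+q^2mr+3|q|^2qm .
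\end{align*}
The last equality uses $2ikr-\bar q_s=r_s+qm(r+\bar q)$. By definition,
$d(t',t)=\psi_1(s_0,t')/\psi_1(s_0,t)$. We average with $\chi\in C_0^\infty(J')$,
$\int\chi=1$, and integrate by parts. This gives
\begin{equation}\label{logd}
\log d+i(t'-t)\omega=\int_t^{t'}(\beta I_2+\alpha I_3)\dd\tau
-\int\chi(s)\int_{s_0}^s\big[qm\big]_{t}^{t'}\dd\xi\dd s ,
\end{equation}
with
\begin{align*}
I_2&=-i\int q\big\{(\chi m)_s+\chi r\big\}\dd s,\\
I_3&=\int\big\{-(\chi q)_sr-\chi q_sr-q_s(\chi m)_s+\chi q^2mr+3\chi|q|^2qm\big\}\dd s .
\end{align*}
Both $I_2$ and $I_3$ are bounded by a constant times the left-hand side of (\ref{rsmall}).
The constant depends on $\|q\|$ for $I_2$, and on $\|q\|_{H^1}$ for $I_3$. This proves (A4).

It also shows that $\log|T(t',t;k)|\le C(1+|k|)^4$ for $\eta\ge\eta_0$, and by (\ref{sym})
for $\eta\le-\eta_0$. For bounded $t$ and $t'$, the constant depends on $q$ only through the
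norms just mentioned. By Gronwall's inequality, $T$ is entire of finite order. We can
therefore apply the Phragm\'en--Lindel\"of principle to $e^{-C'k^4}T$ in the strip
$|\eta|\le\eta_0$. The bound extends to all $k$, with a constant of the same kind. This
proves (A1), and (A2) is Lemma \ref{zeros}.

{\it Step 3: general solutions.} Let $q_n\to q$ as in Definition \ref{sol}. Step 1 applies to
$q$ and to $q_n$ with a common $\eta_0$. The quantities $X$, $N$, $W$, and $m$ of $q_n$
converge to those of $q$ locally uniformly, and $r$ and $m_s$ converge in $L^2(J)$. If
$\alpha\ne0$, then $q_n(t)\to q(t)$ also uniformly in $s$ and weakly in $H^1$, and $I_3$ is
linear in $q_s$. Hence the right-hand side of (\ref{logd}) converges to the same expression
for $q$, locally uniformly in $(t,t',k)$. So $T_n(t',t;k)$ converges for $\eta\ge\eta_0$. By
the uniform bound of Step 2 and Vitali's theorem, it converges locally uniformly for all
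$(t,t',k)$. Consequently,
\[
Y_n(s,t)=X_n(s,s_0)\big|_{t}\;T_n(t,0)\;X_n(s_0,0)\big|_{t=0}
\]
converges to a matrix $Y$, which does not depend on $s_0$. The stated identities, the bound
in (A1), and (\ref{logd}) pass to the limit. Property (A4) follows from (\ref{logd}) and
(\ref{rsmall}) as before. \eop

\begin{lm}\label{compact}
For every solution, the set $\{q(t);\,t\in\R\}$ is relatively compact in $L^2$.
\end{lm}
{\it Proof.} This is clear when $q$ is bounded in $H^1$, so we consider (\ref{per}). For any
$L^2$ potential satisfying (\ref{per}), Step 1 above applies on every translate of
$(0,\ell)$, and $m(s+\ell)=e^{-i\varphi}m(s)$. Thus, for $k=i\eta$ with $\eta$ large, the
larger eigenvalue of $M$ is $\mu=\exp(\eta\ell-i\varphi/2+\int_0^\ell qm\dd s)$. By
(\ref{rsmall}),
\[
\|q\|^2=\lim_{\eta\to\infty}2\eta\,(\eta\ell-\log|\mu|).
\]
So $\tr M$, which is conserved, determines $\|q\|$. If $q(t_n)$ converges weakly, the
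matrices $X$ converge by the Ascoli--Arzel\`a theorem. The weak limit then has the same
$\tr M$, and hence the same norm. The convergence is therefore strong. \eop

\section{Floquet Theorem for the Associated Linear Problem}

In this section, $(Y,N)$ is an admissible pair such that {\it all non-real zeros of $f$ are
simple}. We denote the set of these zeros by $Z$.

For real $k$, $N$ is Hermitian and $f=|N|^2$. So a real zero of $f$ has even order, and $N$
vanishes there to half of that order. It follows that the Riemann surface $\Sigma$ of
$y=\sqrt f$ is a double cover of $\C$ branched exactly over $Z$. If $Z$ is empty, it consists
of two copies of $\C$. We write its points as $\lambda=(k,y)$. The matrices
\[
S(\lambda)=N/y,\qquad \Pi(t;\lambda)=\tfrac12\big(I+N_{(t)}/y\big)
\]
are holomorphic except over $Z$. The matrix $\Pi$ is a projection of rank one, it is
orthogonal for real $k$, and $T(t',t)\Pi(t)=\Pi(t')T(t',t)$. We define
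\[
h(k)=\frac12\sum_{z\in Z\cap\C_+}\log\Big|\frac{k-\bar z}{k-z}\Big|\quad(\eta\ge0),
\qquad h(\bar k)=h(k).
\]
Thus $e^{-2h}=|B|$ in $\C_+$, where $B$ is the Blaschke product with zeros $Z\cap\C_+$. The
function $h$ is non-negative, and harmonic in $\C_+\setminus Z$. It tends to zero at each
real point, since $Z$ has no finite accumulation point. For $\eta\ge2\eta_0$ we have
$h(i\eta)\le C\sum\eta\,|\im z|/(\eta^2+|z|^2)$. So (\ref{dini}) gives
\begin{equation}\label{hint}
h(i\eta)\to0\quad(\eta\to\infty),\qquad
\int_{2\eta_0}^\infty h(i\eta)\frac{{\rm d}\eta}{\eta}<\infty .
\end{equation}

\subsection{Uniform Estimate with respect to $t$}

\begin{pr}\label{uniform}
There is a harmonic function $G$ on $\Sigma$, which is odd in $y$ and vanishes over $\R$,
such that
\begin{equation}\label{key}
\Big|\log\big|T(t+\tau,t;k)\,\Pi(t;\lambda)\big|-\tau G(\lambda)\Big|\le h(k)
\end{equation}
for all $t,\tau\in\R$ and all $\lambda=(k,y)$ with $k\notin Z$.
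\end{pr}
{\it Proof.} Let $\Sigma_+$ be the part of $\Sigma$ over $\C_+$, and set
\[
w(t',t;\lambda)=\log|T(t',t;k)\Pi(t;\lambda)|-h(k).
\]
Near a branch point, $h+\log|y|$ is harmonic, and $N_{(t)}\neq0$ because the zero of $f$ is
simple. Hence $w$ is continuous and subharmonic on all of $\Sigma_+$. It tends to zero at
each real point, because there $T$ is unitary and $|\Pi|=1$. The product of $T(t,t')\Pi(t')$
and $T(t',t)\Pi(t)$ is $\Pi(t)$, whose norm is at least $1$. This gives
\begin{equation}\label{lower}
w(t',t)+w(t,t')\ge-2h .
\end{equation}

We now compare a forward and a backward evolution over two unrelated time intervals. We
claim that
\begin{equation}\label{compare}
\frac{w(t+\tau,t)}{\tau}+\frac{w(t',t'+\tau')}{\tau'}\le0
\qquad\mbox{for all }t,t'\in\R\mbox{ and }\tau,\tau'>0 .
\end{equation}
Fix these four numbers. For $k\in\C_+$, let $u(k)$ be the largest among $0$ and the values
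of the left-hand side at the points over $k$. Put $u=0$ outside $\C_+$. Then $u$ is
continuous and subharmonic on $\C$.

By (A1), $u\le C(1+|k|)^4+C\big|\log|f|\big|$. By Jensen's formula, the mean of
$\big|\log|f|\big|$ over $\{|k|<R\}$ is $O(R^4)$. The mean value inequality therefore gives
$u\le C(1+|k|)^4$.

By (A3) and (A4), for large $k$ in a sector and fixed $t_1,t_2$,
\[
\log|T(t_2,t_1)\Pi(t_1)|=\pm(t_2-t_1)\im\omega+O(1),
\]
where the sign depends only on the sheet. The terms with $\im\omega$ cancel in
(\ref{compare}). Since $h\ge0$, it follows that $u$ is bounded on
$\pi/5\le\arg k\le4\pi/5$. The two remaining angles in $\C_+$ have opening $\pi/5<\pi/4$, so
$u$ is bounded there by the Phragm\'en--Lindel\"of principle. A bounded subharmonic function
on $\C$ is constant. Hence $u=0$, which is (\ref{compare}).

Define $G=\sup\{w(t+\tau,t)/\tau;\ t\in\R,\ \tau>0\}$. By (\ref{compare}), $G$ is finite,
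and $w(t+\tau,t)\le\tau G$ holds for negative as well as positive $\tau$. Together with
(\ref{lower}), this yields
\[
\tau G-2h\le w(t+\tau,t)\le\tau G ,
\]
where the case $\tau=0$ follows by continuity. This is (\ref{key}) on $\Sigma_+$.

As $\tau\to+\infty$, the subharmonic functions $w(\pm\tau,0)/\tau$ converge to $\pm G$,
locally uniformly away from the branch points. So $G$ is harmonic there. Since
$w(1,0)\le G\le-w(-1,0)$, the branch points are removable singularities, and $G$ tends to
zero at the real axis. For $\eta\ge\eta_0$, the multipliers on the two sheets are $d$ and
$d^{-1}$. Letting $\tau\to\infty$ in (\ref{key}), we see that $G(k,y)+G(k,-y)=0$ there, and
hence everywhere.

Finally, we extend $G$ harmonically to $\Sigma$ by $G(\bar k,\bar y)=-G(k,y)$. The adjoint
of $T(t',t)\Pi(t)$ at $(\bar k,\bar y)$ is $T(t,t')\Pi(t')$ at $(k,y)$. So (\ref{key}) holds
over the lower half plane as well. \eop

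\subsection{Taking the Limit along Almost Periods}

Near any point of $\Sigma$ we can write $G=\im\Omega$, where $\Omega$ is holomorphic and is
unique up to a real constant. At a branch point we choose the constant so that $\Omega$
vanishes there; then $\Omega$ is odd in $y$. In every case,
\begin{equation}\label{A}
A(k)=-i\Omega S
\end{equation}
is a traceless holomorphic function of $k$ on a small closed disc ${\cal D}$ centered at the
given point.

\begin{pr}\label{floquet}
For every such ${\cal D}$ and $A$, the function $t\mapsto Y(t;\cdot)e^{-tA}$ is almost
periodic with values in $C({\cal D})$.
\end{pr}
{\it Proof.} {\it Step 1: normalization at infinity.} Choose $\Omega$ on the sheet over
$\{\eta\ge\eta_0\}$ which appears in (A3), and put
\[
g(k)=d(t+\tau,t;k)\,e^{i\tau\Omega(k)} .
\]
By (\ref{key}) and (A3), $\big|\log|g|\big|\le h+C\eta^{-1/2}$, with $C$ independent of $t$
and $\tau$. We use Harnack's inequality for $h$, and the gradient estimate for the harmonic
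function $\log|g|$, on the disc of radius $\eta/4$ about $i\eta$. This gives
\[
|g'(i\eta)/g(i\eta)|\le C\eta^{-1}\big(h(i\eta)+\eta^{-1/2}\big)\qquad(\eta\ge2\eta_0).
\]
By (\ref{hint}), $g(i\eta)$ converges to a number of modulus one as $\eta\to\infty$,
uniformly in $t$ and $\tau$. Taking $\tau=1$ and using (A4), we see that
$e^{i(\Omega-\omega)(i\eta)}$ has a limit of modulus one. By continuity in $\eta$,
$(\Omega-\omega)(i\eta)$ has a real limit. We fix the constant in $\Omega$ so that this limit
is zero. By (A4) again,
\begin{equation}\label{gto1}
g(i\eta)\to1\quad\mbox{as }\eta\to\infty,\ \mbox{uniformly in }t\mbox{ and }\tau .
\end{equation}

{\it Step 2: a Liouville argument.} Continue $y$ and $\Omega$ from this half plane to the
universal cover ${\cal U}$ of $\C\setminus Z$. Since $G$ is single-valued on $\Sigma$ and odd
in $y$, each deck transformation replaces $\Omega S$ by $(\Omega+\nu)S$ with a real constant
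$\nu$. There are countably many such constants $\nu_1,\nu_2,\ldots$. On ${\cal U}$ we define
\begin{align*}
R_\tau(t)&=Y(t+\tau)\,e^{i\tau\Omega S}\,Y(t)^{-1}\\
&=e^{i\tau\Omega}\,T(t+\tau,t)\Pi(t;k,y)+e^{-i\tau\Omega}\,T(t+\tau,t)\Pi(t;k,-y).
\end{align*}
By (\ref{key}),
\begin{equation}\label{Rbound}
|R_\tau(t)|\le2e^{h}\qquad\mbox{on }{\cal U},\ \mbox{for all }t\mbox{ and }\tau .
\end{equation}
On the initial half plane, $R_\tau(t)=W(t+\tau)\diag(g,g^{-1})W(t)^{-1}$. By (\ref{gto1}),
this tends to $I$ along the imaginary axis, uniformly in $t$ and $\tau$.

Let $t_n$ be arbitrary, and let $\tau_n$ satisfy $e^{i\nu_j\tau_n}\to1$ for each $j$. We
claim that $R_{\tau_n}(t_n)\to I$ locally uniformly on ${\cal U}$. By (\ref{Rbound}) and
Montel's theorem, it suffices to show that every limit $R$ of a subsequence equals $I$.

A deck transformation multiplies $R_{\tau_n}(t_n)$ from the right by
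\[
\cos(\nu_j\tau_n)\,I+i\sin(\nu_j\tau_n)\,N_{(t_n)}/y .
\]
This tends to $I$ on the initial half plane, where $N_{(t_n)}/y$ is bounded. Hence $R$ is a
single-valued function on $\C\setminus Z$. Near $z\in Z$, (\ref{Rbound}) gives
$R=O(|k-z|^{-1/2})$. So these singularities are removable, and $R$ is entire. For each entry
$R_{jl}$, the function $R_{jl}^2B$ is bounded by $4$ in $\C_+$ and vanishes at the zeros of
$B$. Division by $B$ preserves this bound, so $|R_{jl}|\le2$ in $\C_+$. The same holds in the
lower half plane. By Liouville's theorem $R$ is constant, and its limit at $i\infty$ is $I$.
This proves the claim.

{\it Step 3: conclusion.} Put $P(t)=Y(t)e^{it\Omega S}$. Then $P(t+\tau)=R_\tau(t)P(t)$, and
$P(t)=R_t(0)Y(0)$ is bounded on each compact subset ${\cal D}$ of ${\cal U}$, uniformly in
$t$. By the claim, for each $\varepsilon>0$ there is an $n$ such that
\[
\sup_t\|P(t+\tau)-P(t)\|_{C({\cal D})}<\varepsilon\qquad
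\mbox{whenever}\quad\max_{j\le n}|e^{i\nu_j\tau}-1|<1/n .
\]
The set of such $\tau$ is relatively dense, so $P$ is almost periodic. Another choice of
$\Omega$ multiplies $P$ by a factor $e^{it\nu S}$, which is periodic in $t$. This proves the
proposition for discs not meeting $Z$. For a disc centered at a point of $Z$, we cover its
boundary by finitely many discs of the former kind and use the maximum principle. \eop

\section{Construction of the Almost Periodic Solutions}

Let $q$ be a solution, and let $Y$ be given by Proposition \ref{lax}.

\subsection{Removal of the Multiple Zeros}

For $z\in\C_+$ and a line $L\subset\C^2$ with orthogonal projection $E_L$, put
\[
D_L(k)=I-\frac{z-\bar z}{k-\bar z}E_L .
\]
This matrix multiplies $L$ by $(k-z)/(k-\bar z)$ and is the identity on $L^\perp$. It
satisfies $D_L(\bar k)^*=D_L(k)^{-1}$.

\begin{lm}\label{reduce}
There are finitely many multiple zeros $z_1,\ldots,z_n\in\C_+$ of $f$, possibly repeated,
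and a product $\Phi(s,t;k)$ of $n$ factors of the above form at these points, with the
following properties.
\begin{itemize}
\item[{\rm(i)}] $\tilde Y=\Phi(s,t)\,Y(s,t)\,\Phi(0,0)^{-1}$ is entire in $k$. It solves
$\tilde Y_s=\tilde U\tilde Y$ with the potential $\tilde q=q+2i(\Phi_1)_{12}$, where
$\Phi=I+\Phi_1/k+O(k^{-2})$. The difference $\tilde q-q$ is continuous in $(s,t)$ and is
bounded in $H^1$ uniformly in $t$.
\item[{\rm(ii)}] There is a matrix $\tilde N$ such that $(\tilde Y(s_0,\cdot),\tilde N)$ is
admissible for every $s_0\in(0,\ell)$, and all non-real zeros of $\tilde f=-\det\tilde N$
are simple.
\item[{\rm(iii)}] A double zero of $f$ occurs at most once among the $z_j$, and it is not a
zero of $\tilde f$.
\end{itemize}
\end{lm}
{\it Proof.} Write $N=N(0,0)$, and let $z\in\C_+$ be a multiple zero of $f$. If $N(z)=0$,
then $N(\bar z)=0$, and we divide $N$ by $(k-z)(k-\bar z)$. This preserves admissibility and
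lowers the order of $f$ at $z$ and $\bar z$ by two.

If $N(z)\ne0$, then $N(z)$ is nilpotent. Let $L$ be its kernel. In an orthonormal basis whose
first vector spans $L$, we have $N_{11}(z)=N_{21}(z)=0$ and $N_{12}(z)\ne0$. Since
$f=N_{11}^2+N_{12}N_{21}$ has a multiple zero at $z$, so does $N_{21}$. Conjugation by $D_L$
multiplies $N_{12}$, and divides $N_{21}$, by $(k-z)/(k-\bar z)$. Hence $N'=D_LND_L^{-1}$ is
holomorphic at $z$ and vanishes there. By symmetry the same is true at $\bar z$. We put
\[
L(s,t)=Y(s,t;z)L,\qquad Y'=D_{L(s,t)}\,Y\,D_L^{-1}.
\]
The residue of $D_L^{-1}$ at $z$ has range $L$, and $D_{L(s,t)}(z)$ annihilates $L(s,t)$. So
$Y'$ is holomorphic at $z$. It satisfies (\ref{sym}), and is therefore entire. The pair
$(Y'(s_0,\cdot),N')$ is admissible: in (A3) we replace $W$ by $D_{L(s_0,t)}W$, and then $d$
is unchanged.

Write $E=E_{L(s,t)}$. For almost every $s$, the function $Y'_sY'^{-1}$ is entire, and as
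$k\to\infty$ it equals $U+2(\im z)[\sigma_3,E]+O(1/k)$. By Liouville's theorem, $Y'$ solves
the equation in $s$ with the potential $q+4(\im z)E_{12}$. Moreover,
\[
E_s=(I-E)U(z)E+EU(z)^*(I-E),
\]
so $E$ is bounded in $H^1$ uniformly in $t$. We can now divide $N'$ by $(k-z)(k-\bar z)$ as
in the first case. By (A2), finitely many such steps remove all non-real multiple zeros.
\eop

\subsection{Almost Periodicity of the Reduced Potential}

We apply section 4 to $(\tilde Y(s_0,\cdot),\tilde N)$. Since $\tilde q$ is bounded in
$L^2$,
\begin{equation}\label{equi}
\big|\tilde Y(s,t)\tilde Y(s',t)^{-1}-I\big|\le C|s-s'|^{1/2}
\end{equation}
uniformly in $t$ and locally uniformly in $k$. In particular, the growth rate $G$ in
(\ref{key}) does not depend on $s_0$. So each point of $\C$ is the center of a disc
${\cal D}$ on which
\begin{equation}\label{PA}
\tilde Y(s,t;k)=P(s,t;k)\,e^{tA(k)},
\end{equation}
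where $A$ is given by (\ref{A}) and is independent of $s$. By Proposition \ref{floquet},
$P(s,\cdot)$ is almost periodic for each $s\in(0,\ell)$. By (\ref{equi}), $P$ is a uniform
limit of its piecewise linear interpolants in $s$ with interior nodes. Hence $P$ is almost
periodic with values in $C([0,\ell]\times{\cal D})$. Also $\det P=1$.

\begin{lm}\label{qtilde}
The function $\tilde q$ is almost periodic from $\R$ to $L^2$.
\end{lm}
{\it Proof.} Consider the map which sends a potential in $L^2$ to its matrix
$X(\cdot,0;0)\in C([0,\ell])$. It is continuous, and it is injective because $Q=X_sX^{-1}$.
By Lemmas \ref{compact} and \ref{reduce}, the closure of $\{\tilde q(t)\}$ is compact. The
restriction of the map to this closure therefore has a uniformly continuous inverse. The
image of $\tilde q(t)$ is $P(\cdot,t;0)P(0,t;0)^{-1}$, which is almost periodic. \eop

\subsection{Taking the Limit $t\to\pm\infty$}

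We treat $t\to+\infty$; the other case is the same. We say that a function is {\it almost
periodic up to $O(\rho)$} if, for $t\ge1$, it is within distance $C\rho(t)$ of an almost
periodic function.

\begin{lm}\label{grass}
Let ${\cal A}$ be a linear operator on a finite dimensional complex vector space, and let
$\Lambda$ be a subspace. Then $t\mapsto e^{t{\cal A}}\Lambda$ is almost periodic up to
$O(1/t)$ in the Grassmannian. If ${\cal A}$ is diagonalizable, the error is
$O(e^{-\gamma t})$ for some $\gamma>0$.
\end{lm}
{\it Proof.} Let $v$ be the exterior product of a basis of $\Lambda$, and let
$\hat{\cal A}$ be the generator of the induced flow on the exterior power. By the Jordan
decomposition,
\[
e^{t\hat{\cal A}}v=t^{l}e^{\kappa t}\big\{v_+(t)+O(1/t)\big\},\qquad
v_+(t)=\sum_je^{i\mu_jt}v_j .
\]
Here the $v_j$ are non-zero eigenvectors with distinct eigenvalues $\kappa+i\mu_j$, and
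$\kappa$ and $\mu_j$ are real. In the diagonalizable case, $l=0$ and the error is
exponentially small. The $v_j$ are linearly independent, so $|v_+(t)|$ is bounded below. The
distance from $v_+(t)$ to the closed cone of decomposable vectors is almost periodic and
tends to zero. It is therefore identically zero. Thus $v_+(t)$ represents an almost periodic
family of subspaces with the required property. \eop

\begin{pr}\label{Phi}
As a function of $t$, $\Phi$ is almost periodic up to $O(\rho)$, where $\rho$ is as in
Theorem {\rm\ref{main}}. Here $\Phi(\cdot,t)$ is regarded as a continuous function from
$[0,\ell]$ to a fixed finite dimensional space of rational matrices in $k$, with the uniform
norm.
\end{pr}
{\it Proof.} Let ${\cal H}$ be the Hardy space of $\C^2$-valued functions on $\C_+$. Put
\[
\Theta(k)=\det\Phi=\prod_{j=1}^n\frac{k-z_j}{k-\bar z_j},\qquad
{\cal K}={\cal H}/\Theta{\cal H}.
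\]
The space ${\cal K}$ has dimension $2n$ and consists of jets at the points $z_j$. Any matrix
which is holomorphic near these points acts on it by multiplication. Let
$\Lambda(s,t)=\Phi(s,t){\cal K}$. Since $\tilde Y\Phi(0,0)=\Phi Y$ and $Y$ acts invertibly,
(\ref{PA}) gives
\[
\Lambda(s,t)=\tilde Y(s,t)\Lambda(0,0)={\cal P}(s,t)\,e^{t{\cal A}}\Lambda(0,0).
\]
Here ${\cal P}$ and ${\cal A}$ are the operators on ${\cal K}$ defined by the matrices $P$
and $A$ near the points $z_j$. The operators ${\cal P}$ and ${\cal P}^{-1}$ are bounded, and
almost periodic in $t$ uniformly in $s$. By Lemma \ref{grass}, $\Lambda$ is almost periodic
up to $O(1/t)$, uniformly in $s$.

If the non-real zeros of $f$ are at most double, Lemma \ref{reduce} (iii) shows that the
$z_j$ are distinct and are not zeros of $\tilde f$. Then ${\cal A}$ is the direct sum of the
matrices $-i(\Omega S)(z_j)$ with $S^2=I$. It is diagonalizable, so the error is
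exponentially small.

It remains to recover $\Phi$ from $\Lambda$. We identify ${\cal K}$ with
${\cal H}\ominus\Theta{\cal H}$, which is a space of rational functions vanishing at infinity.
Both $\Phi$ and $\Theta\Phi^{-1}$ are bounded in $\C_+$ and unitary on $\R$. Hence
$\Theta{\cal H}\subset\Phi{\cal H}$, and the orthogonal complement of $\Lambda$ in ${\cal K}$
is ${\cal H}\ominus\Phi{\cal H}$. The reproducing kernel of this space is
\[
\frac{i}{2\pi}\,\frac{I-\Phi(k)\Phi(\zeta)^*}{k-\bar\zeta},
\]
and it depends linearly on the orthogonal projection of ${\cal K}$ onto the space. If we
multiply the kernel by $2\pi i\bar\zeta$ and let $\zeta\to\infty$, we obtain $I-\Phi(k)$.
Thus $\Phi$ is a fixed affine function of the orthogonal projection onto $\Lambda$, and the
proposition follows. \eop

\noindent{\it Proof of Theorem {\rm\ref{main}}.} We have $q=\tilde q-2i(\Phi_1)_{12}$. By
Lemma \ref{qtilde} and Proposition \ref{Phi}, there is an almost periodic function
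$q_+:\R\to L^2$ such that $\|q(t)-q_+(t)\|_{L^\infty}\le C\rho(t)$ for $t\ge1$. It is
unique, since an almost periodic function tending to zero vanishes.

Choose $\tau_n\to+\infty$ such that $q_+(\cdot+\tau_n)\to q_+$ uniformly. Then
$q(\cdot+\tau_n)\to q_+$ in $L^2$, locally uniformly in $t$. The $H^1$ bounds in Definition
\ref{sol} persist uniformly in time, so a diagonal argument shows that $q_+$ is a solution.
The solution $q_-$ is obtained in the same way. If the non-real zeros of $f$ are simple, then
$\Phi=I$, and $q=\tilde q$ is almost periodic. \eop

\section{Reconstruction of the Filament}

\subsection{The Hasimoto Transformation and Sym's Formula}

From now on $\beta=1$. We identify $\R^3$ with $su(2)$ in such a way that the squared length
of $\xi$ is $\det\xi$ and $\xi\times\xi'=-\frac12[\xi,\xi']$. For a regular solution $q$, put
$F=Y|_{k=0}$ and, following Sym \cite{Sy},
\begin{equation}\label{symf}
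\bx=Y^{-1}\partial_kY\big|_{k=0}.
\end{equation}
Then
\begin{equation}\label{xs}
\begin{aligned}
&F\bx_sF^{-1}=-i\sigma_3,\qquad F\bx_{ss}F^{-1}=-2i\sigma_3Q,\\
&F\bx_tF^{-1}=\partial_kV\big|_{k=0}=2Q-2i\alpha\sigma_3(Q_s+|q|^2).
\end{aligned}
\end{equation}
In the same frame, $\bx_s\times\bx_{ss}$ equals $2Q$, and
$\bx_{sss}+\frac32\bx_{ss}\times(\bx_s\times\bx_{ss})$ equals $-2i\sigma_3(Q_s+|q|^2)$. So
$\bx$ solves the equation in (\ref{closed}).

Conversely, let $\bx$ solve that equation with $|\bx_s|=1$. We choose $F\in SU(2)$ such that
$F\bx_sF^{-1}=-i\sigma_3$ and $Q:=F_sF^{-1}$ is off-diagonal. This parallel frame is unique
up to a diagonal factor depending on $t$, and (\ref{xs}) holds. Comparing $\bx_{st}$ with
$\bx_{ts}$, we find $F_tF^{-1}=V|_{k=0}+i\vartheta\sigma_3$ with a real function $\vartheta$.
The diagonal part of the compatibility condition $F_{st}=F_{ts}$ gives $\vartheta_s=0$, so we
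can choose the diagonal factor to make $\vartheta=0$. The off-diagonal part is then
(\ref{hirota}). Thus $\bx$ is given by (\ref{symf}), up to a fixed rigid motion.

\begin{pr}\label{curve}
For every regular solution $q$, the curve {\rm(\ref{symf})} satisfies {\rm(\ref{asym})} with
almost periodic functions $\bX_\pm:\R\to H^2$. The vector $\bc$ is a real multiple of the
value of $iN(0,0;k)/\sqrt{f(k)}$ at $k=0$. If the non-real zeros of $f$ are simple, then
$\bx-\bc t$ is almost periodic.
\end{pr}
{\it Proof.} We use (\ref{PA}) near $k=0$, where $A=-i\Omega S$ with
$S=\tilde N/\tilde f^{1/2}$. The function $\Omega$ is real on the real axis, because $G$
vanishes there. Write $S=W_0\sigma_3W_0^{-1}$ with $W_0$ holomorphic near $0$. Then
\[
Y=\Xi\,e^{-it\Omega\sigma_3}\,C_0,\qquad
\Xi=\Phi(s,t)^{-1}P(s,t)W_0,\qquad C_0=W_0^{-1}\Phi(0,0).
\]
The determinant of $\Xi$ is independent of $(s,t)$. By Proposition \ref{Phi}, $\Xi$ and
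$\Xi^{-1}$ are almost periodic up to $O(\rho)$, uniformly in $s$ and in $k$ near $0$. At
$k=0$, with a prime denoting $\partial_k$, formula (\ref{symf}) becomes
\[
\bx=-it\Omega'\,C_0^{-1}\sigma_3C_0
+C_0^{-1}e^{it\Omega\sigma_3}\,\Xi^{-1}\Xi'\,e^{-it\Omega\sigma_3}C_0+C_0^{-1}C_0' .
\]
We define $\bc t$ to be the first term. The construction in Lemma \ref{reduce} shows that
$C_0^{-1}\sigma_3C_0=\pm N(0,0)/\sqrt f$, which gives the direction of $\bc$.

Since $\Omega(0)$ is real, $\bx-\bc t$ and $F$ are almost periodic up to $O(\rho)$ in
$C([0,\ell])$. By (\ref{xs}) and Theorem \ref{main}, the same holds for $\bx_s$ and
$\bx_{ss}$ in $L^2$. The triple $(\bx-\bc t,\bx_s,\bx_{ss})$ lies in the closed subspace
$\{(\bX,\bX_s,\bX_{ss});\ \bX\in H^2\mbox{ with values in }\R^3\}$. So does its almost
periodic part, because its distance to this subspace is almost periodic and tends to zero.
This proves (\ref{asym}). If the non-real zeros are simple, then $\Phi=I$ and there are no
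error terms. \eop

As in the proof of Theorem \ref{main}, each of $\bc t+\bX_\pm$ is a limit in $H^2$, locally
uniformly in $t$, of translates $\bx(\cdot,t+\tau_n)-\bc\tau_n$. Hence it solves the same
equation in the sense of distributions.

\subsection{The Case of a Closed Filament}

{\it Proof of Theorem {\rm\ref{thclosed}}.} The global solution exists by \cite{NT,TN}. The
matrices $F(s+\ell,t)$ and $F(s,t)$ are parallel frames of the same curve, and both satisfy
$\vartheta=0$. So they differ by a constant diagonal factor, which we write as
$\pm e^{i\varphi\sigma_3/2}$. Thus $q$ is a regular solution of (\ref{hirota}),
(\ref{per}), and Proposition \ref{curve} gives (\ref{asym}).

At $t=0$, the matrix $\hat Y=F^{-1}Y$ solves $\hat Y_s=k\bx_s\hat Y$ with $\hat Y(0)=I$, and
$M(0,0;k)=\pm\hat Y(\ell;k)$. Expanding in $k$ and using that the curve is closed, we obtain
\begin{equation}\label{closure}
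M(0,0;k)=\pm\Big\{I+k^2\int_0^\ell\bx_0\times\bx_{0s}\dd s+O(k^3)\Big\} .
\end{equation}
This contains the closure condition of Grinevich and Schmidt \cite{GS}. By
(\ref{closure}) and Proposition \ref{curve}, $\bc$ is parallel to the impulse when the
latter is not zero.

For the last assertion we may assume $\ell=2\pi$ by scaling. The unit circle corresponds to
$q=1/2$ and $\varphi=0$, and so to
\[
f(k)=\sin^2\Big(2\pi\sqrt{k^2+1/4}\,\Big).
\]
This function has simple zeros at $\pm i/2$, a zero of order four at $0$, and double zeros
at $\pm\frac12\sqrt{n^2-1}$ for $n\ge2$. In any horizontal strip, it is bounded away from
zero outside the discs of radius $1/8$ about these points.

Let $\bx_0$ be close to the circle in $H^2$. Then the frame can be chosen so that
$(q(0),\varphi)$ is close to $(1/2,0)$ in $L^2\times\R$. By the Neumann series, $f$ is
uniformly close to the above function on the strip $|\eta|\le\eta_0$, which contains all the
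zeros. By Rouch\'e's theorem, all zeros lie in the discs, and their number in each disc is
unchanged. By (\ref{closure}), all four zeros near $0$ are exactly at $0$. In each of the
other discs with real center, the two zeros are real or complex conjugate. Hence all
non-real zeros are simple, and $\bx-\bc t$ is almost periodic. \eop

\subsection{The Case of a Filament between Walls}

{\it Proof of Theorem {\rm\ref{thwall}}.} For $\alpha=0$, (\ref{xs}) gives
$F\bx_tF^{-1}=2Q$ and $F\bx_{ts}F^{-1}=2Q_s$. Therefore the time derivative of the boundary
conditions in (\ref{wall}) is exactly (\ref{robin}). By the same formulas, the assumptions
on $\bx_0$ imply that its Hasimoto transform belongs to $H^2$ and satisfies (\ref{robin}).
So the correspondence of section 6.1 matches the solutions of (\ref{wall}) in the stated
class with the regular solutions of (\ref{hirota}), (\ref{robin}) having this initial datum.
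There is exactly one such regular solution \cite{Ca}, and Proposition \ref{curve} gives
(\ref{asym}).

If $b_0\neq0$ or $b_1\ne0$, one end of the filament stays in a bounded set, and so
$\bc=\boldsymbol{0}$. If $b_0=b_1=0$, the boundary conditions are invariant under
translations. In both cases the translates $\bx(\cdot,t+\tau_n)-\bc\tau_n$ satisfy the
boundary conditions, and so do their limits $\bc t+\bX_\pm$. \eop

\end{document}
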